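# Closing Lemmas for Dissipative Systems in Infinite Dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the $C^1$ closing lemma for maps of an arbitrary Banach space that have compact derivative and are injective on a compact attractor. For semilinear parabolic equations with backward uniqueness, including the two-dimensional Navier–Stokes equations, we prove the ergodic closing lemma: every ergodic measure is approximated by periodic solutions after a $C^1$-small change of the nonlinearity. No hyperbolicity, spectral gap, or inertial manifold is assumed. Both results rest on the loss of rank under iteration.

## I. Introduction

Periodic solutions are a standard tool for studying chaotic partial differential equations. In shear flow, for instance, a single unstable periodic solution can reproduce the main statistics of turbulence [1]. It is natural to ask whether the recurrent motions of such equations can always be approximated by periodic ones, at least after a small change of the equation.

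In finite dimensions the answer is given by Pugh's $C^1$ closing lemma [2], [3] and Mañé's ergodic closing lemma [4], [5]. There are extensions to various classes of endomorphisms [6]–[8] and to impulsive flows [9]. These results rely on a linear perturbation lemma whose constants depend on the dimension.

The qualitative theory of dissipative systems in infinite dimensions [10], [11] has, to our knowledge, no counterpart of either theorem. The closest results are those of Lian and Young [12], [13]. They find periodic orbits of $C^2$ systems on Hilbert spaces without perturbation, but require a measure with no zero Lyapunov exponents apart from the flow direction. Attractors have finite box dimension [14], [15], but this does not reduce the problem to finite dimensions, since an attractor need not lie in any finite-dimensional Lipschitz manifold [16].

This paper proves Pugh's theorem for maps of Banach spaces and Mañé's theorem for parabolic equations. The starting point is an idea of Burden, Revzen and Sastry [17]: the rank of the iterates of a non-invertible return map stabilizes, leaving a low-dimensional part on which the map is invertible. We use a quantitative form of this idea along nonperiodic orbits. Up to an error $\kappa^m$, a product of $m$ compact derivatives has rank bounded independently of $m$. The number of opportunities to perturb therefore grows while the number of directions to control stays fixed.

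### Organization

Section II develops the linear theory. Section III applies it, first to maps and then to parabolic equations. Section IV gives examples, and Section V states the limits of the results.

## II. Products of Compact Operators

This section establishes the rank bound and uses it to construct two norms, one for each theorem of Section III.

### A. Notation

Let $X$ be a real Banach space with closed unit ball $B$. We write $|\cdot|$ for the norms of both $X$ and $X^*$, and set $\|G\|_{C^1}=\sup_x(|G(x)|+\|DG(x)\|)$. Fix a smooth $\psi:[0,\infty)\to[0,1]$ that equals $1$ near $0$, vanishes on $[1,\infty)$, and has $|\psi'|\le2$.

**Definition 1.** A family $\mathcal T$ of operators on $X$ is *uniformly compact* if its norms are bounded by some $L\ge2$ and, for each $\kappa>0$, there is $n(\kappa)$ such that every set $TB$, $T\in\mathcal T$, is covered by $n(\kappa)$ balls of radius $\kappa$.

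A norm-compact set of compact operators is uniformly compact. Given $T_1,T_2,\ldots\in\mathcal T$, put
$$P_0=I,\qquad P_k=T_1\cdots T_k,\qquad q_k(\xi)=|P_k^*\xi|\quad(\xi\in X^*).$$
Then $q_{k+1}\le Lq_k$. In our applications, $P_kv$ is the present effect of a displacement $v$ made $k$ steps ago.

Finitely many weights $r_k\ge0$ with $r_0>0$ define an equivalent norm
$$\|z\|^2=\inf\Big\{\sum_k\frac{|v_k|^2}{r_k^2}\ :\ z=\sum_kP_kv_k\Big\},\tag{1}$$
where indices with $r_k=0$ are omitted. Its dual norm is $N=(\sum r_k^2q_k^2)^{1/2}$. By Hahn–Banach,
$$r\,q_j\le\theta N\quad\Longrightarrow\quad r\|P_jv\|\le\theta|v|\ \text{ for all }v.\tag{2}$$

Call a representation of $z\ne0$ *efficient* if the sum of squares in (1) is at most $(1.01\|z\|)^2$. When that sum is split in two, one part is at most half the total. Hence an efficient representation satisfies, for every $j$,
$$\sum_{k\ge j}P_kv_k\ \text{ is within }\|\cdot\|\text{-distance }0.72\|z\|\text{ of }0\text{ or of }z.\tag{3}$$

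### B. Rank of Long Products

The following lemma replaces the constant-rank hypothesis of [17]. The use of covering numbers goes back to [14], [15].

**Lemma 1.** *For every $\kappa\in(0,1)$ there are $J,m_0$, depending only on $\mathcal T$ and $\kappa$, with the following property. For $m\ge m_0$ there is a closed subspace $Z\subset X^*$ of codimension at most $J$ such that*
$$q_k(\xi)\le\kappa^m|\xi|\qquad(\xi\in Z,\ m\le k\le2m).$$

*Proof.* Put $\lambda=\kappa/L$ and $n=n(\lambda/2)$, and choose $J\ge1$ with $2^J\ge n$. By induction, $P_mB$ is covered by $n^m$ balls of radius $(\lambda/2)^m$.

Suppose $P_mB$ is not within distance $\lambda^m$ of any subspace of dimension at most $J$. Choose $v_0,\ldots,v_J\in P_mB$, each farther than $\lambda^m$ from the span of its predecessors. The points
$$\sum_j c_jv_j,\qquad c_j\in[0,1/(J+1)]\cap2^{1-m}\mathbb Z,$$
lie in $P_mB$. Considering the last differing coefficient shows that their mutual distances exceed $2(\lambda/2)^m$. There are at least $(2^{m-1}/(J+1))^{J+1}$ of them, which exceeds $n^m$ for large $m$. This is a contradiction.

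Let $Z$ be the annihilator of the resulting subspace. On $Z$ we have $q_k\le L^mq_m\le\kappa^m|\cdot|$. ∎

### C. Balanced Norms

We now choose weights so that no single displacement has much effect on the norm (1). For maps, a displacement is produced by a perturbation located one step earlier.

**Lemma 2.** *For every $\theta\in(0,1)$ there are $n$ and weights $r_0,\ldots,r_n>0$ such that*
$$r_k\|P_{k+1}v\|\le\theta|v|\qquad(0\le k\le n).$$

For differential equations, the perturbation continues after the displacement begins. We then need an estimate one step later.

**Lemma 3.** *Let $\theta,\kappa\in(0,1)$, and let $m$ be large in terms of $\mathcal T,\theta,\kappa$. There are weights, supported on $\{0\}\cup(m,2m]$, with $r_0=\kappa^m$ and $\max_{k>m}r_k=1$, such that*
$$r_k\|P_{k-1}v\|\le\theta|v|\qquad(m<k\le2m).$$

Both proofs use the next proposition. Its equalization of traces is a version of the normalization of Barthe and Forster [18], [19].

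**Proposition 1.** *Let $\rho,\rho_1,\ldots,\rho_n$ be equivalent norms on a Banach space. Suppose $\rho\le\rho_k$ everywhere, and $\rho_k\le2\rho$ on a closed subspace $Z$ of codimension at most $J$.*

*(i) There is a complement $W$ of $Z$, depending only on $\rho$ and $Z$, such that for $\xi=\xi_Z+\xi_W$,*
$$\tfrac12\rho_k(\xi)\le\rho(\xi_Z)+\rho_k(\xi_W)\le(6J+4)\rho_k(\xi).$$

*(ii) There are $a_k\ge0$, not all zero, such that*
$$a_k\rho_k\le C_Jn^{-1/2}\Big(\sum_ja_j^2\rho_j^2\Big)^{1/2}\quad\text{for all }k,$$
*where $C_J$ depends only on $J$.*

*Proof.* Lifting an Auerbach basis of the quotient by $Z$ gives a complement with $\rho(\xi_W)\le2J\rho(\xi)$. Then $\rho(\xi_Z)\le(2J+1)\rho_k(\xi)$. Since $|\rho_k(\xi)-\rho_k(\xi_W)|\le2\rho(\xi_Z)$, part (i) follows.

By (i), it suffices to prove (ii) for the norms $|t|+\rho_k(w)$ on $\mathbb R\oplus W$, a space of dimension $d\le J+1$. By John's theorem we may assume that their squares are given by positive definite matrices $M_k$.

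For $w$ in the probability simplex, put $Q=\sum w_kM_k$. The map
$$w\longmapsto\big(d^{-1}w_k\operatorname{tr}(Q^{-1}M_k)\big)_k$$
is a continuous self-map of the simplex that sends each face into itself. It is therefore onto. Choose a preimage of the barycenter. Then $w_kM_k\le(d/n)Q$, and we take $a_k=\sqrt{w_k}$. ∎

*Proof of Lemma 2.* Put $\kappa=\theta/2$ and $\rho_k^2=\sum_{j=0}^k\kappa^{-2j}q_j^2$. Lemma 1, applied with $\kappa^2/2$, gives a subspace $Z$ on which $\rho_{2m}\le2\rho_m$. Its codimension is bounded independently of $m$.

Apply Proposition 1 to $\rho=\rho_m$ and $\rho_{m+1},\ldots,\rho_{2m}$. Set $a_k=0$ for all other indices, and define
$$r_j^2=\kappa^{-2j}\sum_{k\ge j}a_k^2.$$
The positive weights form an initial segment, and $N^2=\sum a_k^2\rho_k^2$. Moreover,
$$r_j^2q_{j+1}^2=\kappa^{-2j}a_j^2q_{j+1}^2+\kappa^2r_{j+1}^2q_{j+1}^2\le L^2a_j^2\rho_j^2+\kappa^2N^2.$$
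The right side is at most $(L^2C_J^2/m+\kappa^2)N^2$, which is at most $\theta^2N^2$ for large $m$. Now use (2). ∎

*Proof of Lemma 3.* Put $\lambda=(\kappa/2)^m$, $\rho=\lambda|\cdot|$, and $\rho_k^2=q_k^2+\rho^2$ for $m\le k\le2m$. By Lemma 1, these norms satisfy the hypotheses of Proposition 1 with $J$ independent of $m$. The constants $C_1,C_2$ below depend only on $\mathcal T$ and $\kappa$.

We claim that
$$\rho_{k-1}\le C_2\rho_k\tag{4}$$
for at least half of the indices $k\in(m,2m]$. By Proposition 1(i), it suffices to prove this on $W$, which we may assume nonzero.

Let $B_k$ be the unit ball of $\rho_k$ in $W$. Since $B_{k-1}\subset LB_k$, the numbers
$$\log\frac{\operatorname{vol}(LB_k)}{\operatorname{vol}B_{k-1}}$$
are nonnegative. Their sum is at most $Jm\log L+J\log(2L^m/\lambda)\le C_1m$. Thus at least half of them are at most $2C_1$.

If $U\subset V$ are symmetric convex bodies in $W$ and $V$ contains a point of $U$-norm $t$, then $\operatorname{vol}V\ge(t/J)\operatorname{vol}U$. This follows by projecting along that point. For the selected indices we obtain $LB_k\subset Je^{2C_1}B_{k-1}$, proving (4).

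Apply Proposition 1(ii) to these indices, normalize $\max a_k=1$, and put $r_k=a_k$. Since $m\lambda^2\le r_0^2$, we have $\sum a_k^2\rho_k^2\le N^2$. Therefore
$$r_kq_{k-1}\le C_2C_J(2/m)^{1/2}N.$$
Take $m$ large and use (2). ∎

## III. Dissipative Dynamical Systems

We treat maps first. The argument for parabolic equations builds on this one, but needs the invariant measure to place its last perturbation.

Both proofs use the following consequence of continuous differentiability: as $x,y\to p$,
$$f(x)-f(y)=Df(p)(x-y)+o(|x-y|).$$

### A. Closing Nonwandering Orbits of Maps

A point is *nonwandering* if each of its neighborhoods $V$ meets $f^n(V)$ for some $n\ge1$.

**Assumption 1.** The map $f:X\to X$ is $C^1$. The compact set $K$ satisfies $f(K)=K$ and uniformly attracts a neighborhood of itself. The restriction $f|_K$ is injective, and $Df(x)$ is compact for $x\in K$.

**Theorem 1.** *Under Assumption 1, let $p\in K$ be nonwandering and let $\varepsilon>0$. There is a smooth $G:X\to X$, with finite-dimensional range and $\|G\|_{C^1}\le\varepsilon$, such that $f+G$ has a periodic point within $\varepsilon$ of $p$.*

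*Proof.* We may assume that $p$ is not periodic. Its backward orbit $p_0=p,p_1,\ldots$ in $K$ then consists of distinct points. Apply Lemma 2 to $T_k=Df(p_k)$, with $\theta$ small.

Take a sequence of orbit segments whose two ends tend to $p$. We shorten each as in Pugh's selection argument [2]. Let $\delta$ be the $\|\cdot\|$-distance between its ends. If an interior point is closer than $3\delta/4$ to an end, keep the subsegment between those two points and repeat. The ends move by a total of at most three times the initial value of $\delta$.

We obtain segments $x_0,\ldots,x_\ell$ with $x_0,x_\ell\to p$ such that, for $\delta=\|x_0-x_\ell\|$,
$$\|x_j-x_0\|,\ \|x_j-x_\ell\|\ge3\delta/4\qquad(0<j<\ell).\tag{5}$$
If $\delta=0$ infinitely often, take $G=0$. Otherwise assume $\delta>0$.

Since $p$ is not periodic, $\ell\to\infty$. For fixed $k$, the points $x_{\ell-k}$ therefore approach $K$. Compactness and injectivity give $x_{\ell-k}\to p_k$.

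Choose an efficient representation $x_0-x_\ell=\sum_{k=0}^nP_kv_k$, and define
$$z_{n+1}=x_{\ell-n-1},\qquad z_k=f(z_{k+1})+v_k\quad(1\le k\le n),\qquad z_0=x_0.$$
For $k\ge1$,
$$f^k(z_k)=x_\ell+\sum_{j\ge k}P_jv_j+o(\delta).\tag{6}$$
Consequently the errors $e_k=z_k-f(z_{k+1})$ eventually satisfy $|e_k|\le2\delta r_k$ for all $0\le k\le n$.

Put $\sigma_k=\delta r_k/(100\theta)$. We claim that every other point of the cycle
$$x_0,\ldots,x_{\ell-n-2},z_{n+1},\ldots,z_1$$
is at distance at least $\sigma_k$ from $z_{k+1}$. For the other $z$'s this holds because the $p_k$ are distinct. Suppose $|x_j-z_{k+1}|<\sigma_k$. Lemma 2 gives
$$\|x_{j+k+1}-f^{k+1}(z_{k+1})\|\le0.01\delta+o(\delta).$$
By (3) and (6), the interior point $x_{j+k+1}$ is within $0.74\delta$ of an end. This contradicts (5).

Choose unit functionals $\xi_1,\ldots,\xi_s$ norming all differences of points of the cycle. For a large even integer $t$, the seminorm
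$$|x|_*=\Big(\frac1s\sum_j\xi_j(x)^t\Big)^{1/t}$$
is at most $|x|$, and is at least $|x|/2$ on those differences. It is smooth off its kernel. Set
$$G(x)=\sum_{k=0}^n\psi\big(2|x-z_{k+1}|_*/\sigma_k\big)e_k.$$
The terms eventually have disjoint supports, the cycle is an orbit of $f+G$, and $\|G\|_{C^1}\le800\theta+o(1)$. Take $800\theta<\varepsilon$. ∎

**Remark 1.** If $f$ and $Df$ are uniformly continuous, conjugating by a small translation makes $p$ itself periodic.

### B. Gluing Solutions of Parabolic Equations

Let $Y$ be a Banach space whose norm is $C^1$ away from zero, such as a Hilbert space or $L^p$ with $1<p<\infty$. Let $A$ be a sectorial operator on $Y$ with compact resolvent and spectrum in $\operatorname{Re}\lambda>0$. For $0\le\alpha<1$, give $X=D(A^\alpha)$ the norm $|A^\alpha\cdot|_Y$. We consider
$$\dot u+Au=F(u),\qquad F\in C^1(X,Y).\tag{7}$$

We use the following standard facts [10, Ch. 3]. Equation (7) defines a continuous local semiflow $S_t$ on $X$. The map $(t,x)\mapsto S_tx$ is $C^1$ for $t>0$. The operators $DS_t(x)$ are compact for $t>0$, and locally bounded in norm up to $t=0$.

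**Assumption 2.** The set $K\subset X$ is compact, and each $S_t$ maps $K$ bijectively onto itself.

Thus $S_t$ extends to a continuous flow on $K$. Fix $L\ge2$ bounding $\|DS_t\|$ near $K$ for $0\le t\le1$. The family $\mathcal T=\{DS_1(x):x\in K\}$ is uniformly compact. We count equilibria as periodic solutions, so a nonperiodic solution in $K$ is injective and has nonzero velocity.

For $h\in(0,1]$, fix a smooth $\chi:[0,h]\to[0,1]$ equal to $0$ on $[0,h/3]$ and to $1$ on $[2h/3,h]$.

**Lemma 4.** *Given $h$ and $\varepsilon>0$, there is $\Gamma\ge L$ with the following property. Let $p(t)$ be a nonperiodic solution in $K$. Consider a sequence of pairs of solutions $y_0,y_1$ and numbers $e>0$ with*
$$y_0(0)\to p(0),\qquad |y_1(0)-y_0(0)|\le e\to0.$$
*Eventually the curve $z=(1-\chi)y_0+\chi y_1$ solves $\dot z+Az=F(z)+G(z)$ on $[0,h]$, for some $G\in C^1(X,Y)$ with $\|G\|_{C^1}\le\varepsilon$ that vanishes outside the $\Gamma e$-neighborhood of $z([h/3,2h/3])$.*

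We call this neighborhood the *tube* of the gluing.

*Proof.* The defect of $z$ is
$$w=\chi'(y_1-y_0)+(1-\chi)F(y_0)+\chi F(y_1)-F(z).$$
It is supported in $[h/3,2h/3]$ and satisfies $|w|_Y\le C_he$, with $C_h$ independent of $p$. The curves $y_0,y_1,z$ converge to $p$ uniformly on $[0,h]$, and in $C^1$ away from $0$. Hence $w'\to0$ uniformly.

Choose a finite smooth partition of unity $\varphi_j$ near $[h/3,2h/3]$, with no point in three supports. Make it fine enough that each support lies in the interior of a compact interval $I_j\subset(0,h)$ on which $\xi_j(\dot p)>|\dot p|/2$, for some unit functional $\xi_j$.

Eventually the same inequality holds for $\dot z$. The equation $\xi_j(z(s_j(x)))=\xi_j(x)$ then defines a $C^1$ function $s_j$ on a slab, with values in $I_j$. It satisfies $\|Ds_j\|=O(1)$ and $\|D(z\circ s_j)\|\le2$. Define
$$G(x)=\sum_j\psi\Big(\frac{|x-z(s_j(x))|}{\Gamma e}\Big)\,(\varphi_jw)(s_j(x)),$$
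extending each term by zero outside its slab.

Because $p$ is injective, eventually at most two terms are nonzero near any point. For the same reason, the $j$th term at $z(t)$ equals $\varphi_j(t)w(t)$. Thus $G\circ z=w$ and $\|G\|_{C^1}\le12C_h/\Gamma+o(1)$. Take $\Gamma$ large. ∎

### C. Balls of Comparable Measure

Let $\mu$ be an ergodic probability measure on $K$ that is not carried by a periodic solution. Then almost every point is nonperiodic. Here $B(x,r)$ denotes a closed ball in $K$.

We use Mañé's theorem [15]: a compact set mapped onto itself by a $C^1$ map with compact derivative has finite upper box dimension.

**Lemma 5.** *There is $D$, depending only on $K$, with the following property. Given $n\ge1$ and $R\ge3L^n$, there are $\delta_\nu\to0$, points $y_\nu\in K$ converging to a nonperiodic point, and Borel sets $\Omega_\nu\subset K$ such that the balls*
$$B_\nu=B(y_\nu,\delta_\nu),\qquad B'_\nu=B(S_ny_\nu,R\delta_\nu)$$
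*satisfy:*

*(i) $0<\mu(B'_\nu)\le R^D\mu(B_\nu)$;*

*(ii) $\mu(B'_\nu\setminus\Omega_\nu)=o(\mu(B_\nu))$;*

*(iii) if $\tau_\nu\ge1$ and $S_{\tau_\nu}B'_\nu$ meets $B'_\nu$, then $\tau_\nu\to\infty$, and the time average of $S_tx$ over $[-\tau_\nu,0]$ tends to $\mu$ uniformly for $x\in\Omega_\nu$.*

*Proof.* For some $D_0$ and all small $\delta$, the set $K$ has a partition into at most $\delta^{-D_0}$ Borel sets of diameter at most $\delta$. Bounding the entropy of this partition gives
$$-D_0\log(1/\delta)\le\Phi(\delta):=\int\log\mu(B(x,\delta))\,d\mu(x)\le0.$$
Telescoping over powers of $3R$ yields $\delta_\nu\to0$ with
$$\Phi(3R\delta_\nu)-\Phi(\delta_\nu)\le(D_0+1)\log3R.$$
By invariance, the left side is the integral of
$$\log\frac{\mu(B(S_nx,3R\delta_\nu))}{\mu(B(x,\delta_\nu))}.$$
This function is nonnegative because $R\ge L^n$. With $D=4(D_0+1)$, it is therefore at most $D\log R$ on a set of measure at least $1/2$.

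Fix a compact set $K_0\subset\operatorname{supp}\mu$ of nonperiodic points with $\mu(K_0)>3/4$. Its intersection $\Lambda_\nu$ with the preceding set has measure at least $1/4$.

By compactness, the least return time $\ge1$ of the balls $B(S_ny,R\delta_\nu)$ tends to infinity uniformly for $y\in K_0$. The ergodic theorem then provides sets $\Omega_\nu$, with $\mu(\Omega_\nu)\to1$, for which (iii) holds for any choice of $y_\nu\in K_0$.

Choose a maximal family $y^j\in\Lambda_\nu$ for which the balls $B(S_ny^j,R\delta_\nu)$ are disjoint. The tripled balls cover $S_n\Lambda_\nu$, so
$$\sum_j\mu(B(y^j,\delta_\nu))\ge R^{-D}/4.$$
The disjoint balls together contain at most $\mu(K\setminus\Omega_\nu)=o(1)$ of measure outside $\Omega_\nu$. Some $y^j$ therefore satisfies (ii). Take it as $y_\nu$. ∎

### D. Closing Typical Solutions

We identify a periodic solution with its time average, a probability measure on $X$.

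**Theorem 2.** *Under Assumption 2, let $\mu$ be an ergodic probability measure on $K$. For every $\varepsilon>0$ and every weak neighborhood $O$ of $\mu$, there is $G\in C^1(X,Y)$ with $\|G\|_{C^1}\le\varepsilon$ such that*
$$\dot u+Au=F(u)+G(u)\tag{8}$$
*has a periodic solution in $O$. Moreover, $G$ vanishes outside the $\varepsilon$-neighborhood of $K$.*

*Proof.* We may assume that $\mu$ is not carried by a periodic solution.

**Step 1: constants.** Put
$$M_0=(100L)^{6D},\qquad M=\lceil8M_0\rceil+2,\qquad h=\frac1{2M}.$$
Take $\Gamma$ from Lemma 4, and put
$$H=4L(2\Gamma)^M,\qquad\theta=\frac1{400L\Gamma}.$$
Fix $m$ as in Lemma 3 with $\kappa=1/H$. The order matters: $M$ will bound the number of obstacles, and it does not depend on $H$ or $m$.

Apply Lemma 5 with $n=3m$ and $R=(100L)^{6m}$. The points $x_\nu=S_{2m}y_\nu$ converge to $p(0)$ for a nonperiodic solution $p$ in $K$. From now on we drop $\nu$ from most of the notation. All assertions concern large $\nu$, and we pass to subsequences freely.

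**Step 2: a chain of metrics.** Take the weights of Lemma 3 for $T_k=DS_1(p(-k))$. For $0\le i\le m$, put $U_i=DS_i(p(0))$ and $\gamma_i=H^{i-m}$, and define
$$\|z\|_i^2=\inf\Big\{\frac{|v_0|^2}{\gamma_i^2}+\sum_{k>m}\frac{|v_k|^2}{r_k^2}\ :\ z=v_0+U_i\sum_{k>m}P_kv_k\Big\}.$$
Then $\|\cdot\|_0$ is the norm of Lemma 3, and the analogue of (3) holds for each $i$. Since $H\ge L$ and $\max r_k=1$,
$$\|DS_1(p(i))z\|_{i+1}\le\|z\|_i,\qquad\|z\|_i\le|z|/\gamma_i,\tag{9}$$
$$\|P_{2m}z\|_0\le L^m|z|,\qquad|z|\le L^{4m}\|z\|_m.$$

On $K$, define $d_i(y,y')=\|S_iy-S_iy'\|_i$. For points tending to $p(0)$, (9) gives $d_{i+1}\le(1+o(1))d_i$. Let $E_i$ be the $d_i$-ball about $x_\nu$ of radius $2L^m100^i\delta_\nu$. Then
$$S_{2m}B_\nu\subset E_0\subset\cdots\subset E_m\subset S_{-m}B'_\nu,$$
and all these sets shrink to $p(0)$. By Lemma 5(i), some $i<m$ satisfies
$$\mu(E_{i+1})\le M_0\,\mu(E_i).\tag{10}$$
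Fix this $i$, and let $\eta$ be the radius of $E_i$.

**Step 3: a return with few obstacles.** Choose a nonperiodic solution $u(s)$ in $K$ that is generic for $E_i$, $E_{i+1}$ and $E_{i+1}\setminus S_{-m}\Omega_\nu$.

Since $p$ is not periodic, the times when $u(s)\in E_{i+1}$ form clusters of diameter $o(1)$, separated by gaps tending to infinity. Call these clusters *passages*. A passage is *close* if it comes within $d_{i+1}$-distance $50\eta$ of $x_\nu$. A close passage is *bad* if it misses $S_{-m}\Omega_\nu$.

Let $c=\|\dot p(i)\|_i>0$. During a passage, $\dot u(s+i)=\dot p(i)+o(1)$, so the passage spends time at most $3\eta/c$ in $E_i$. Its $d_{i+1}$-speed is at most $2c$, so a close passage spends time at least $\eta/c$ in $E_{i+1}$.

Passages meeting $E_i$ therefore have frequency at least $\omega=c\mu(E_i)/(3\eta)$. By (10), close passages have frequency at most $3M_0\omega$. By Lemma 5(ii), bad passages have frequency $o(\omega)$. Hence there is a block of at most $M$ consecutive close passages, none bad, whose first and last members are distinct and meet $E_i$.

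**Step 4: selecting the ends.** Choose times $a<b$ in those two passages with $u(a),u(b)\in E_i$, and write $d=d_i(u(a),u(b))$.

If some $s\in[a+1,b-1]$ has $u(s)$ at $d_i$-distance less than $3d/4$ from an end, keep the segment between $s$ and that end. Repeat until
$$d_i(u(s),u(a)),\ d_i(u(s),u(b))\ge3d/4\qquad(a+1\le s\le b-1).\tag{11}$$
Now $0<d\le2\eta$, and both ends are within $d_i$-distance $7\eta$ of $x_\nu$. They belong to distinct close passages of the block.

**Step 5: the early gluings.** Choose an efficient representation
$$u(a+i)-u(b+i)=v_0+U_i\sum_{k>m}P_kv_k.$$
Follow $u(b+t)$ from time $t=-2m-2$. At each time $-k$ with $k>m$ and $r_k>0$, add $v_k$ to the current state. Call the resulting solution $z_k$. Then
$$z_k(i)=u(b+i)+U_i\sum_{j\ge k}P_jv_j+o(d).\tag{12}$$
Smooth each jump on $[-k,-k+h]$ by Lemma 4, with $e=2dr_k$.

We claim that these tubes miss $u([a+i+1,b-2m-2])$. Otherwise there are $s$ in that interval and $t\in[-k,-k+h]$ with
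$$|u(s)-z_k(t)|\le(\Gamma+L)e\le4\Gamma dr_k.$$
At time $-k+1$, the corresponding solutions differ by at most $4L\Gamma dr_k$. Lemma 3 and (9) give
$$\|u(s-t+i)-z_k(i)\|_i\le4L\Gamma\theta d+o(d)=0.01d+o(d).$$
By (3) and (12), $u(s-t)$ is within $d_i$-distance $0.74d$ of $u(a)$ or $u(b)$. Since $s-t\in[a+1,b-1]$, this contradicts (11).

**Step 6: the last gluing.** Let $z$ be the solution following the last of these jumps. By (12),
$$|z(i)-u(a+i)|\le e_0:=2d\gamma_i.$$
We remove obstacles to the final gluing by taking shortcuts, in the spirit of Hayashi [20]. Start with $a_0=a$ and $t_0=i$. Suppose that $j<M$ and
$$|z(t_j)-u(a_j+t_j)|\le e_j:=(2\Gamma)^je_0,\qquad i\le t_j\le i+jh.$$
Try to glue $z$ to $u(a_j+\cdot)$ on $[t_j,t_j+h]$, using $e=e_j$. Stop if the tube misses $u([a_j+i+1,b-2m-2])$.

Otherwise there are $s$ in that interval and $t_{j+1}\in[t_j,t_j+h]$ with $|z(t_{j+1})-u(s)|\le e_{j+1}$. Discard the attempted gluing and put $a_{j+1}=s-t_{j+1}$. Then
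$$a_j+\tfrac12\le a_{j+1}\le b-1.$$
Flowing to time $i+1$ gives
$$|u(a_{j+1}+i+1)-u(a+i+1)|\le L(e_{j+1}+e_0)\le d\gamma_{i+1}.$$
By (9), $d_{i+1}(u(a_{j+1}),u(a))\le2\eta$. Thus $a_{j+1}$ lies in a close passage of the block, strictly later than that of $a_j$. There are at most $M$ such passages, so the procedure stops at some $j<M$.

**Step 7: the periodic solution.** The glued curve on $[-2m-2,i+1]$, followed by $u([a_j+i+1,b-2m-2])$, is a closed curve of period $\tau=b-a_j$.

The glued part converges uniformly to an injective arc of $p$. Its tubes are therefore disjoint, and each meets that part only during its own gluing interval. By Steps 5 and 6, they also miss the rest of the closed curve. The sum of the perturbations from Lemma 4 makes this curve a solution of (8), and has the required norm and support.

The passage containing $b$ is not bad, and $S_mu(a_j),S_mu(b)\in B'_\nu$. By Lemma 5(iii), $\tau\to\infty$ and the average of $u$ over $[a_j,b]$ tends to $\mu$; bounded shifts of this interval do not affect the limit. The closed curve differs from that segment only during a bounded time. Its average therefore tends to $\mu$ as well. ∎

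**Corollary 1.** *Under Assumption 2, let $p$ lie in the support of an invariant probability measure on $K$. Then arbitrarily $C^1$-small changes of $F$ produce periodic solutions passing arbitrarily near $p$.*

*Proof.* Every open ball about $p$ has positive measure for some ergodic component. Apply Theorem 2 to that component. ∎

For a generic nonlinearity, no further perturbation is needed. Let $C_b^1(X,Y)$ be the Banach space of $C^1$ maps with finite $C^1$ norm.

**Corollary 2.** *For $G$ in a residual subset of $C_b^1(X,Y)$, every ergodic measure of (8) whose support satisfies Assumption 2 is a weak limit of periodic solutions of the same equation.*

*Proof.* A nonconstant periodic solution of period $\tau$ can be made persistent by a small perturbation. Choose a $C^1$ retraction $\pi$ of a neighborhood onto its orbit, and add $\lambda(x-\pi(x))$ with a cutoff. This multiplies the transverse Floquet multipliers by $e^{\lambda\tau}$. They are eigenvalues of a compact operator, so for small $\lambda\ne0$ none equals $1$. Persistence follows from the implicit function theorem.

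The space $X$ is separable, so its probability measures have a countable base. For $O$ in this base, let $\mathcal U_O$ be the interior of the set of $G$ for which (8) has a periodic solution in $O$. The maps $G$ lying on none of the boundaries $\partial\mathcal U_O$ form a residual set.

Let $G$ be such a map, and let $\mu\in O$ be a nonperiodic ergodic measure as in the statement. Theorem 2 and persistence give $G\in\overline{\mathcal U_O}$. Hence $G\in\mathcal U_O$. ∎

**Remark 2.** Injectivity in Assumption 2 is automatic when $Y$ is a Hilbert space, $A$ is self-adjoint, and $\alpha\le1/2$. This is the backward uniqueness theorem [21], [22, Ch. III].

## IV. Examples

### A. Navier–Stokes Equations

Consider incompressible flow in a smooth bounded planar domain, with no-slip boundary conditions and a time-independent force $g\in L^2$. Let $Y$ be the usual space of divergence-free $L^2$ fields, $\Pi$ the Leray projection, and $A$ the Stokes operator multiplied by the viscosity. Put
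$$X=D(A^{3/4}),\qquad F(u)=\Pi(g-u\cdot\nabla u).$$
Since $X\subset L^\infty\cap H^1$, the map $F$ is smooth. The global attractor is compact in $X$, and backward uniqueness holds on it [22].

Theorem 2 therefore applies at every positive viscosity. Each ergodic statistical state is approximated by time-periodic flows after adding an arbitrarily $C^1$-small autonomous feedback force.

### B. A Periodic Delay Equation

Consider
$$\dot x(t)=-x(t)+g(t,x(t-1)),\qquad x\in\mathbb R^d,$$
where $g$ is bounded, $C^1$, of period one in $t$, and injective in its second argument. The period map on $X=C([-1,0],\mathbb R^d)$ is
$$f(\phi)(s-1)=e^{-s}\phi(0)+\int_0^se^{t-s}g(t,\phi(t-1))\,dt.$$
It is $C^1$, and both it and its derivative are compact by Arzelà–Ascoli. It has a bounded absorbing set, hence a compact global attractor. It is injective because $\dot x+x$ on $[0,1]$ determines $\phi$.

Theorem 1 applies to every nonwandering point of this attractor. The perturbation can be read as a small reset applied once per period, computed from the state one period earlier.

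## V. Discussion

We proved the $C^1$ closing lemma for maps of Banach spaces with compact derivative and an attractor on which they are injective. We also proved the ergodic closing lemma for semilinear parabolic equations with backward uniqueness. In [17], loss of rank produces an exact low-dimensional subsystem. Here an approximate reduction along one long orbit segment is enough, even when no finite-dimensional invariant manifold contains the attractor.

The results have three limits. First, both theorems use injectivity on $K$, although the derivative need not be injective. Second, the perturbation in Theorem 2 depends on the whole state, and we do not show that it can be chosen in the local form $g(x,u,\nabla u)$. Third, for parabolic equations we treat points in the supports of invariant measures. Closing an arbitrary nonwandering point by changing only the nonlinearity is not proved here; our argument would need a replacement for the obstacle count in Step 3.
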